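\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\LG}{{}^{L}G}
\newcommand{\LH}{{}^{L}H}
\newcommand{\mathdef}{\textsf}

\title{Stable twisted transfer and cyclic base change over local function fields}
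\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over a local field of positive characteristic, every test function on a twisted simply connected group transfers to the principal endoscopic group, and we determine the image of the transfer. Dually, stable characters lift to twisted characters, compatibly with Genestier--Lafforgue parameters. There is no restriction on the characteristic. The result includes wildly ramified cyclic base change, the lift from $F_4$ to $E_6$ in characteristic $2$, the lift from $G_2$ to $\mathrm{Spin}_8$ in characteristic $3$, and their rigid inner twists. The method is to transfer functions with regular support, project them to bounded ramification, and pass to a limit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This paper establishes stable twisted endoscopic transfer for simply connected groups over a local field $F$ of arbitrary characteristic $p>0$. The result has two parts. The geometric part matches orbital integrals. The spectral part lifts characters and shows that the lifting is the one predicted by Langlands functoriality.

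We begin with the context. Genestier and Lafforgue \cite{GL} attach a semisimple parameter $\psi_\pi\colon W_F\to\LG$ to each irreducible representation $\pi$ of a reductive group $G(F)$. The refined local Langlands correspondence is a conjectural description of the resulting packets, and Dillery \cite{Dil} shows that its rigid and isocrystal forms are equivalent. Both forms are governed by character identities. Ordinary endoscopy does not relate a parameter with central centralizer to any smaller group, and to reach such parameters one needs twisted endoscopy. The basic case is cyclic base change: local Galois groups are solvable, so every parameter becomes unramified after a chain of cyclic extensions. The wild steps of such a chain have degree $p$.

In characteristic zero, twisted transfer is a theorem of Waldspurger and Ng\^o \cite{Wal97,Wal08,Ngo} (see \cite{Lab} for base change), and its spectral form is due to Arthur, M\oe glin and Waldspurger \cite{Art,MW16}. The proofs descend to Lie algebras by means of the Jordan decomposition and the exponential map. Neither is available over $F$. Moreover, the twisting automorphism is not even semisimple when $p$ divides its order.

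Let $G$ be a simply connected semisimple group over $F$, and let $\Gt$ be a form of the coset $G\theta$, where $\theta$ is a pinned automorphism (Definition \ref{def:tw}). The \mathdef{principal endoscopic group} $H$ is the quasi-split group with dual $\widehat{G}^\theta$, and it comes with an inclusion $\xi\colon\LH\to\LG$. The main examples are:
\begin{center}
\begin{tabular}{lllllll}
\toprule
$G$ & $\mathrm{Res}_{E/F}H_E$, $E/F$ cyclic & $E_6$ & $\mathrm{Spin}_8$ & $\mathrm{Spin}_{2n+2}$ & $\mathrm{SL}_{2n}$ & $\mathrm{SL}_{2n+1}$\\
order of $\theta$ & $[E:F]$ & $2$ & $3$ & $2$ & $2$ & $2$\\
$H$ & $H$ & $F_4$ & $G_2$ & $\mathrm{Sp}_{2n}$ & $\mathrm{Spin}_{2n+1}$ & $\mathrm{Sp}_{2n}$\\
\bottomrule
\end{tabular}
\end{center}
Both $\Gt$ and $H$ map to the Steinberg base $\fc$ of $H$, and we write $\chi$ for either map. A regular point of $\fc(F)$ is a \mathdef{norm} if it lies in $\chi(\Gt(F))$. Test measures $\phi$ on $\Gt(F)$ and $f$ on $H(F)$ \mathdef{match} if
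\[
\chi_*\phi=\chi_*f.
\]
This is the usual equality of stable orbital integrals (\S\ref{ss:match}). A distribution is \mathdef{stable} if it kills the kernel of $\chi_*$.

\begin{theorem}\label{main}
Let $F$ be a local field of any characteristic $p>0$.
\begin{enumerate}
\item Every test measure on $\Gt(F)$ matches a test measure on $H(F)$. A test measure $f$ on $H(F)$ arises in this way if and only if its stable orbital integrals vanish at all regular points that are not norms.
\item For each stable virtual character $\Theta$ of $H(F)$ there is a unique virtual twisted character $\widetilde\Theta$ of $\Gt(F)$ with $\widetilde\Theta(\phi)=\Theta(f)$ for all matching pairs. It satisfies
\[
\widetilde\Theta(\delta)=\Theta(\gamma)\qquad\text{whenever $\chi(\delta)=\chi(\gamma)$ is regular.}
\]
Every stable virtual twisted character is of the form $\widetilde\Theta$. If all constituents of $\Theta$ have parameter $\psi$, then all constituents of $\widetilde\Theta$ have parameter $\xi\circ\psi$.
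\item For each discrete series representation $\pi$ of $H(F)$ there is such a $\Theta$ with parameter $\psi_\pi$ and $\widetilde\Theta\neq0$. In particular, $G(F)$ has an irreducible $\Gt(F)$-invariant representation with parameter $\xi\circ\psi_\pi$.
\end{enumerate}
\end{theorem}

For base change, the identity in (2) is Shintani's identity, and $\xi\circ\psi$ corresponds to $\psi|_{W_E}$.

The closest earlier results in positive characteristic are as follows. Henniart and Lemaire \cite{HL11} construct base change for $\mathrm{GL}_n$. Gordon and Hales \cite{GH} prove ordinary transfer for Lie algebras when $p$ is large. Bartling and Ito \cite{BI} obtain fundamental lemmas in positive characteristic by the method of close fields, a route suggested in \cite[\S1.3]{LMW}. Feng \cite{Feng} treats base change of degree $\ell\ne p$ for mod $\ell$ representations; see also \cite{CF}. Twisted harmonic analysis in arbitrary characteristic is developed in \cite{HL17}, on which we rely.

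We now describe the proof. Transfer is easy for measures supported on regular elements, so the difficulty lies near the singular set. We do not analyze orbital integrals there. Instead we use the idempotent $e_\fr$ of the Bernstein center that selects parameters trivial on a given open subgroup $\fr$ of inertia. We need three facts:
\begin{enumerate}
\item[(a)] $e_\fr$ preserves matching (Proposition \ref{idem});
\item[(b)] $e_\fr$ involves only finitely many Bernstein components (Theorem \ref{finite});
\item[(c)] an invariant distribution involving finitely many components is determined by its restriction to the regular set (Proposition \ref{limit}).
\end{enumerate}
Together they show that a linear form which kills all transferable measures is zero. We know no reference for (b) or (c) in the required generality, so we prove them. For recent work related to (c), see \cite{AAGKS,Tsai}.

\begin{remark}
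We do not prove the refined correspondence itself, and we do not determine the coefficients of $\widetilde\Theta$. We also treat neither non-principal endoscopic data nor groups that are not simply connected.
\end{remark}

\subsection{Overview}
In \S\ref{s:prelim} we set up twisted groups and deduce the fundamental lemma from characteristic zero. In \S\ref{s:sing} we prove (c). In \S\ref{s:global} we prove (a) by a global argument and deduce Theorem \ref{main}(1). In \S\ref{s:func} we extend (a) to all excursion operators and prove parts (2) and (3). Appendix \ref{app} proves (b), together with the stability of evaluation at the identity. It uses only \S\ref{s:prelim}, \S\ref{s:sing} and \S\ref{ss:geom}.

\subsection{Notation and terminology}
We write $O$, $\varpi$ and $q$ for the ring of integers, a uniformizer and the residue cardinality of a nonarchimedean local field. We fix an isomorphism $\overline{\mathbb{Q}}_\ell\cong\bC$ with $\ell\neq p$. A \mathdef{test measure} is a locally constant, compactly supported multiple of a Haar measure, and $\cH(\Gt)$ is the space of test measures on $\Gt(F)$. Once a Haar measure is fixed, we regard test measures as functions. For a compact open subgroup $J$, the probability Haar measure on $J$ is $e_J$. For a group $G$ over a global field $K$ with adele ring $\bA$ we put $[G]=G(K)\backslash G(\bA)$.

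\section{Preliminaries}\label{s:prelim}

\subsection{Twisted groups}
Let $\mathbf G$ be a pinned simply connected Chevalley group over $\mathbb Z$, with maximal torus $\mathbf T$ and Weyl group $W$. Let $\theta$ be a pinned automorphism, and let $\mathbf A$ be the group of pinned automorphisms commuting with $\theta$. The smooth group $\mathcal A=(\mathbf G/Z(\mathbf G)^\theta)\rtimes\mathbf A$ acts on $\mathbf G\rtimes\langle\theta\rangle$.

\begin{definition}\label{def:tw}
A \mathdef{twisted group} over a field $k$ is the twist $(G,\Gt,G^+)$ of $(\mathbf G,\mathbf G\theta,\mathbf G\rtimes\langle\theta\rangle)$ by an $\mathcal A$-torsor over $k$. It is \mathdef{split} if the torsor is trivial.
\end{definition}

The definition includes all $Z$-rigid inner twists of the quasi-split forms, in the sense of \cite{Dil}, with $Z=Z(G)^\theta$. We allow $\theta=1$, so every simply connected group is itself a twisted group. Over nonarchimedean local fields and global function fields one has $H^1(k,G)=1$, by theorems of Kneser, Bruhat--Tits and Harder \cite{Har75}. In particular $\Gt(k)\ne\emptyset$.

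The group $\widehat G^\theta$ is connected and adjoint, and its simple roots are the restrictions of those of $\widehat G$. Its dual $\mathbf H$ is therefore simply connected, with maximal torus $\mathbf T_\theta=\mathbf T/(1-\theta)\mathbf T$ and Weyl group $W^\theta$. Twisting by the induced $\mathbf A$-torsor gives the quasi-split group $H$. We form both $L$-groups with the image of the Galois group in $\mathbf A$.

The quotient $\mathbf T_\theta/W^\theta$ is an affine space whose coordinates, the fundamental characters of $\mathbf H$, are permuted by $\mathbf A$. Its twist $\fc$ is thus a vector space over $k$. The fundamental weights $\omega$ of $\mathbf H$ are the sums of the $\theta$-orbits of fundamental weights of $\mathbf G$. The trace of $g\theta$ on the Weyl module of highest weight $\omega$ restricts on $\mathbf T\theta$ to a $W^\theta$-invariant function on $\mathbf T_\theta$ with leading term $\omega$, and these restrictions freely generate $\mathbb Z[\mathbf T_\theta]^{W^\theta}$. Hence the projection $\mathbf T\theta\to\mathbf T_\theta/W^\theta$ extends to a unique conjugation-invariant morphism on $\mathbf G\theta$ (cf.\ \cite{XZ}). Twisting gives
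\[
\chi\colon\Gt\to\fc.
\]
Put $D=\prod_\beta(1-\beta)$, where $\beta$ runs over the roots of $\mathbf H$. This is a function on $\fc$, and hence on $\Gt$ and $H$. Points with $D\neq0$ are called \mathdef{regular}; they form open sets $\fc^\rs$, $\Gt^\rs$, $H^\rs$.

\begin{lemma}\label{fibers}
The map $\Gt^\rs\to\fc^\rs$ is smooth. For $c\in\fc^\rs(k)$ the fiber $X_c$ is a homogeneous space under $G$, whose stabilizers are canonically identified with a $k$-torus $I_c$. If $T_c$ is the corresponding torus for $H$, there is a canonical isogeny $I_c\to T_c$, $a\mapsto a_H$, and $\chi(\delta a)=\chi(\gamma a_H)$ for $\delta\in\Gt$ and $\gamma\in H$ above $c$.
\end{lemma}

\begin{proof}
We may work over $\bar k$. Since $\theta$ permutes a basis of $X^*(\mathbf T)$, the group scheme $\mathbf T^\theta$ is a torus. One has
\begin{equation}\label{jac}
\det(1-\Ad(t\theta)\mid\mathfrak g/\mathfrak t)=D(t).
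\end{equation}
Indeed, an orbit of roots with sum $N\alpha$ contributes $1-N\alpha(t)$, except that in type $A_{2n}$ certain pairs of orbits with the same sum contribute $(1-N\alpha(t))(1+N\alpha(t))$. The corresponding root of $\mathbf H$ is $N\alpha$, respectively $2N\alpha$.

Every element of $\mathbf G\theta$ normalizes a Borel subgroup \cite[Theorem 7.2]{Ste68}. It is thus conjugate to some $tu\theta$ with $u$ in the standard maximal unipotent subgroup, and $\chi(tu\theta)=\chi(t\theta)$. If $D(t)\neq0$, then \eqref{jac} and the height filtration show that $tu\theta$ is conjugate to $t\theta$. So $\mathbf G\times(\mathbf T\theta)^\rs\to\Gt^\rs$ is surjective, and it is smooth by \eqref{jac}. Since $\mathbf H$ is simply connected, $W^\theta$ acts freely on $\mathbf T_\theta^\rs$. Smoothness of $\chi$ and transitivity follow.

By \eqref{jac} the stabilizer of a regular $t\theta$ is smooth with identity component $\mathbf T^\theta$. It therefore normalizes $Z_{\mathbf G}(\mathbf T^\theta)=\mathbf T$, and freeness shows that it equals $\mathbf T^\theta$. The isogeny is the twist of $\mathbf T^\theta\to\mathbf T_\theta$.
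\end{proof}

\subsection{Matching}\label{ss:match}
In this subsection $F$ may have any characteristic. Fix invariant volume forms $\omega_G$ and $\omega_\fc$. Their quotient is an invariant form on $X_c$, so it equals $\omega_G/\omega_c$ for an invariant form $\omega_c$ on $I_c$. For $\phi=\phi_0|\omega_G|$ the measure $\chi_*\phi$ gives no mass to the set $D=0$, and on $\fc^\rs(F)$ it has the locally constant density
\[
S(c,\phi)=\sum_{\delta\in X_c(F)/G(F)}\int_{I_c(F)\backslash G(F)}\phi_0(g^{-1}\delta g)\,|\omega_G/\omega_c|
\]
(cf.\ \cite{FLN}). The Jacobian of $\mathbf T_\theta\to\mathbf T_\theta/W^\theta$ is the Weyl denominator. Together with \eqref{jac}, this shows that $|\omega_c|$ is $|D(c)|^{-1/2}$ times the measure given by $d\log$ of a basis of $X^*(I_c)$, up to a constant independent of $c$. So $S(c,\phi)$ is the usual normalized stable orbital integral, and matching means $S(c,\phi)=S(c,f)$ for all regular $c$.

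The quotient stack $[X_c/G]$ is a gerbe banded by $I_c$. Since $H^1(F,G)=1$, the point $c$ is a norm exactly when this gerbe is neutral, and then $X_c(F)/G(F)$ is an $H^1(F,I_c)$-torsor. Call $c$ \mathdef{elliptic} if $I_c$ is anisotropic. In that case $H^2(F,I_c)=0$, so elliptic points are norms. Every regular point lies in $\chi(H(F))$, by \cite{Kot82} and \cite[\S8.6]{BS}. As $\chi$ is submersive on regular elements, we obtain:

\begin{lemma}\label{regtransfer}
Every $\phi$ supported on $\Gt^\rs(F)$ has a match on $H(F)$. Every $f$ supported on $H^\rs(F)$ whose stable orbital integrals vanish off the norms has a match on $\Gt(F)$.\qed
\end{lemma}

\subsection{Representations and parameters}\label{ss:reps}
From now on $F$ has characteristic $p$. An irreducible \mathdef{twisted character} is the restriction to $\Gt(F)$ of the character of a smooth representation of $G^+(F)$ which is irreducible under $G(F)$. The following results hold in all characteristics, also for twisted Levi subgroups \cite{HL17} (see \cite{BDK} for the untwisted form of the third).
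\begin{enumerate}
\item[(R1)] Twisted characters are locally constant functions on the regular set. The Weyl integration formula and the formula for induced characters hold there.
\item[(R2)] A test measure killed by all twisted characters is killed by all $G(F)$-invariant distributions.
\item[(R3)] The twisted characters belonging to a Bernstein component are spanned by the members of finitely many families, each induced from the unramified twists of one representation of a twisted Levi subgroup.
\end{enumerate}

Let $\mathcal E$ be the algebra of functions on semisimple parameters of the form $\psi\mapsto P(\psi(w_1),\dots,\psi(w_n))$, where $w_i\in W_F$ and $P$ is a $\widehat G$-invariant regular function on $(\LG)^n$. It separates conjugacy classes. We use the following facts from \cite{Laf18} and \cite[Th\'eor\`emes 0.1 and 1.1, Remarque 1.2, \S8]{GL}; see also \cite[Theorem I.9.6]{FS} and \cite{LH}.
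\begin{enumerate}
\item[(P1)] The map $\pi\mapsto\psi_\pi$ is compatible with class field theory, twisting by characters, parabolic induction, and restriction to the derived group.
\item[(P2)] Each $\zeta\in\mathcal E$ defines an element of the Bernstein center that acts on $\pi$ by $\zeta(\psi_\pi)$.
\item[(P3)] A cuspidal automorphic representation $\pi$ of a reductive group over a global function field, with central character of finite order, has a semisimple Galois parameter $\sigma$. At every place $w$ the semisimplified restriction of $\sigma$ is $\psi_{\pi_w}$, which at unramified places is the Satake parameter.
\end{enumerate}
We let $\mathcal E$ act on $\cH(\Gt)$ by left convolution, and on $\cH(H)$ through $\xi$.

Let $\fr$ be an open subgroup of inertia which is normal in $W_F$ and acts trivially on $\widehat G$. By (P1), the condition that $\psi_\pi$ is trivial on $\fr$ depends only on the Bernstein component of $\pi$. It defines an idempotent $e_\fr$ in the Bernstein center, both for $G$ and for $H$. Any test measure is fixed by $e_\fr$ once $\fr$ is small enough.

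We will use the following observation more than once.
\begin{equation}\label{finitemap}
\parbox{0.85\linewidth}{The coordinate ring of a torus of unramified twists is finite over the ring generated by the coefficients of the characteristic polynomial of a Frobenius element in a faithful self-dual representation of $\LG$.}
\end{equation}
Indeed, after an isogeny the eigenvalues are constant multiples of characters of the torus, and these characters generate a subgroup of finite index.

\subsection{The fundamental lemma}
Call the twisted group \mathdef{unramified} if it comes from an unramified $\mathbf A$-torsor. Then $\xi$ induces a homomorphism $b$ from the spherical Hecke algebra of $G$ to that of $H$.

\begin{proposition}\label{FL}
In the unramified case, $h*\theta$ matches $b(h)$ for every spherical measure $h$.
\end{proposition}

\begin{proof}
First consider a field of characteristic zero. For the principal datum one has $s=1$, and every restricted root of type $R_1$ or $R_2$ comes from $H$. So the transfer factor of \cite{KS99,KS12}, without its discriminant term, is constant. The twisted fundamental lemma holds for all spherical functions and in all residue characteristics \cite{LMW,LW}. By \S\ref{ss:match} it says that $\chi_*(h*\theta)=C\chi_*b(h)$ with $C$ independent of $h$. Comparing total masses for the unit element gives $C=1$.

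We pass to $F$ by close fields. All the varieties involved are defined over the Witt ring $W(\mathbb F_q)$. Let $h$ be the probability measure on $G(O)\lambda(\varpi)G(O)$. Then $\chi_*(h*\theta)$ is the image of Haar measure under
\[
G(O)^2\to\fc(F),\qquad(k,k')\mapsto\chi(k\lambda(\varpi)k'\theta).
\]
For some $N$ depending only on $\lambda$, the product of this map with $\varpi^N$ is polynomial in $(k,k',\varpi)$ over $W(\mathbb F_q)$. So the masses of the cosets of $\varpi^m\fc(O)$ depend only on the $W(\mathbb F_q)$-algebra $O/\varpi^{m+N}$ and its element $\varpi$. The same holds for $H$. The matrix of $b$ in the double coset bases depends only on $q$ and the root data. Finally, $O/\varpi^{m+N}$ is also a quotient of the ring of integers of a field of characteristic zero. Hence the two measures agree on the cosets of $\varpi^m\fc(O)$, for every $m$.
\end{proof}

\section{Distributions near the singular set}\label{s:sing}

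An invariant distribution $\Theta$ on $\Gt(F)$ is \mathdef{bounded} if $\Theta(\phi)=\Theta(e*\phi)$ for all $\phi$, where $e$ is the idempotent of a finite set of Bernstein components. Let $\phi^{[n]}$ be the restriction of $\phi$ to the set $|D|>q^{-n}$. It is a test measure with regular support. The aim of this section is:

\begin{proposition}\label{limit}
If $\Theta$ is bounded, then $\Theta(\phi)=\lim_n\Theta(\phi^{[n]})$ for every $\phi\in\cH(\Gt)$.
\end{proposition}

We use the compact open subgroups $U_x^{(n)}$ of Schneider and Stuhler \cite[\S I.2]{SS}, attached to points $x$ of the building. They depend only on the facet of $x$, are compatible with automorphisms, and have Iwahori factorizations.

\subsection{Reduction to compact elements}
Let $\delta\in\Gt(F)$. Some power of $\delta$ is a semisimple element of $G(F)$. So there are opposite parabolic subgroups $MN$ and $MN^-$, normalized by $\delta$, such that the eigenvalues of $\Ad\delta$ on $\mathfrak n$, $\mathfrak m$, $\mathfrak n^-$ have absolute value $<1$, $=1$, $>1$ respectively. The element $\delta$ fixes a point $x_0$ of the reduced building of $M$. The next lemma is the theorem of Deligne and Casselman \cite{Del76,Cas}, stated for distributions. The same proof applies to twisted Levi subgroups.

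\begin{lemma}\label{cass}
There is a compact open subgroup $J_M\subset M(F)$ such that the conjugation map $G(F)\times\delta J_M\to\Gt(F)$ is submersive, and such that it pulls back the character of any admissible representation $V$ of $G^+(F)$ to $1\otimes\Theta_{V_N}$. Here $V_N$ is the unnormalized Jacquet module.
\end{lemma}

\begin{proof}
On the fiber above $x_0$ of the extended building of $M$, the element $\delta$ acts by an affine map whose linear part has finite order. Choose a point $x$ of minimal displacement in this fiber, view it in the building of $G$, and put $J=U_x^{(n)}=J_{N^-}J_MJ_N$. Each $m\in\delta J_M$ normalizes $J_M$, contracts $J_N$, expands $J_{N^-}$, and has the same pair of parabolic subgroups as $\delta$. Consequently the conjugation map
\begin{equation}\label{doublecoset}
J\times^{J_M}\delta J_M\longrightarrow J\delta J
\end{equation}
is injective. Its Jacobian is the constant $|\det(\Ad\delta\mid\mathfrak n^-)|=[J\delta J:J]$. So it is bijective and identifies the uniform probability measures.

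The pullback of $\Theta_V$ is invariant in the first variable, hence of the form $1\otimes\Theta'$. By \eqref{doublecoset}, $\Theta'(\delta*e_{J_M})$ is the trace of $e_J\delta e_J$ on $V^J$. By Jacquet's lemma this operator lifts the action of $\delta$ along the surjection $V^J\to V_N^{J_M}$, and it is nilpotent on the kernel. Thus $\Theta'$ and $\Theta_{V_N}$ agree on $\delta*e_{J_M}$. The same argument applies to every $m\in\delta J_M$ and every larger $n$, so $\Theta'=\Theta_{V_N}$.
\end{proof}

\subsection{Compact elements}
We need a uniform estimate for sublevel sets.

\begin{lemma}\label{sublevel}
Let $Y$ be a smooth geometrically irreducible $F$-variety, $\Omega\subset Y(F)$ a nonempty compact open set, and $E$ a finite-dimensional space of regular functions on $Y$. There are $C,\epsilon>0$ such that
\[
\vol\{y\in\Omega:|P(y)|\le t\sup\nolimits_\Omega|P|\}\le Ct^\epsilon\qquad\text{for all $t>0$ and all nonzero $P\in E$.}
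\]
\end{lemma}

\begin{proof}
The unit sphere of $E$ and the set $\Omega$ are compact, so we may work near one pair $(P_0,y_0)$. The germ of $P_0$ at $y_0$ is nonzero. After a linear change of local coordinates, Weierstrass preparation in the variables $(P,y)$ writes $P(y)$ as a unit times a monic polynomial in $y_1$, of some degree $d$. If $d\ge1$, such a polynomial has absolute value at most $t$ on a set of measure $O(t^{1/d})$.
\end{proof}

Keep $\delta$, $M$ and $x_0$ as above. Let $\mathcal K\subset M(F)$ be the parahoric subgroup of $x_0$, and put $A_n=\{\delta'\in\delta\mathcal K:|D(\delta')|\le q^{-n}\}$.

\begin{lemma}\label{compact}
Let $V$ range over the representations of the group generated by $M(F)$ and $\delta$ whose restriction to $M(F)$ has finite length and lies in a fixed finite set of Bernstein components.
\begin{enumerate}
\item The restrictions of the characters $\Theta_V$ to $\delta\mathcal K$ span a finite-dimensional space.
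\item For each $V$ and each test measure $\phi$ on $\delta\mathcal K$, we have $\Theta_V(\phi1_{A_n})\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the reduced building of $M$. Fix $r$ such that every $V$ is the sum of its subspaces $V^{U_x}$, where $U_x=U_x^{(r)}$. Put $\mathcal K_m=U_{x_0}^{(m)}$.

\emph{Step 1: a fixed point formula} (cf.\ \cite{MS12}). We claim that $V^{\mathcal K_m}$ lies in the sum of the $V^{U_y}$ with $y$ at distance $O(m)$ from $x_0$. Given $x$, choose an apartment through $x_0$ and $x$, and a positive system for which $x-x_0$ is dominant. Define $y$ by
\[
\alpha(y-x_0)=\min(\alpha(x-x_0),Cm)\qquad\text{for all simple roots $\alpha$,}
\]
with $C$ a large constant. For a positive root $\alpha$, the $\alpha$-part of $U_y$ lies in $U_x$. The $(-\alpha)$-part lies in $U_x$ if $\alpha(y-x)=0$. Otherwise $\alpha(y-x_0)\ge Cm$, and it lies in $\mathcal K_m$. Hence $U_y\subset\mathcal K_mU_x$, and so $e_{\mathcal K_m}V^{U_x}\subset e_{\mathcal K_m}V^{U_y}$. This proves the claim.

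Let $\Sigma_m$ be the fixed point set of $\mathcal K_{C'm}$, for a large integer $C'$. It is a finite convex subcomplex of radius $O(m)$. It is stable under $\delta\mathcal K$ and contains all the points $y$ above. By \cite[Theorem 2.4]{MS10}, the chain complex of $\Sigma_m$ with coefficients $\sigma\mapsto V^{U_\sigma}$ resolves $\sum_{x\in\Sigma_m}V^{U_x}$. For $\phi$ supported on $\delta\mathcal K$ and right $\mathcal K_m$-invariant, we obtain
\begin{equation}\label{lef}
\Theta_V(\phi)=\int\phi(\delta')\sum_{\sigma\subset\Sigma_m,\ \delta'\sigma=\sigma}\pm\tr(\delta'\mid V^{U_\sigma}),
\end{equation}
where the signs depend only on dimensions and orientations.

Up to $M(F)$-conjugacy, only finitely many pairs $(\sigma,\delta'U_\sigma)$ occur in \eqref{lef} as $m$ varies. Indeed, we can move $\sigma$ into a fixed chamber by an element whose image in $\mathrm{Hom}(X^*(M)_F,\mathbb R)$ is bounded, and this moves $\delta'$ into a fixed compact set. This proves (1). It also shows that, for fixed $V$, the traces in \eqref{lef} are bounded.

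\emph{Step 2: counting.} The measure $\phi1_{A_n}$ is $\mathcal K_m$-invariant for some $m=O(n)$. The number of $\mathcal K$-orbits of facets in $\Sigma_m$ is polynomial in $n$, because each orbit meets a fixed apartment through $x_0$. For $\sigma$ in that apartment, let $\mathcal K_\sigma$ be its stabilizer in $\mathcal K$. The elements of $\delta\mathcal K$ that stabilize $\sigma$, if there are any, form a coset $\delta'\mathcal K_\sigma$. The set $A_n$ is invariant under $\mathcal K$-conjugation. So the orbit of $\sigma$ contributes to $\Theta_V(\phi1_{A_n})$ at most a constant times
\begin{equation}\label{ratio}
\vol(A_n\cap\delta'\mathcal K_\sigma)/\vol(\mathcal K_\sigma).
\end{equation}
It suffices to show that \eqref{ratio} is $O(q^{-\epsilon n})$, uniformly in $\sigma$.

\emph{Step 3: the uniform bound.} Let $y$ be the barycenter of $\sigma$. Let $P\subset M$ be the parabolic subgroup with roots $\alpha(y-x_0)\ge0$, and $L$ its Levi factor. The group $\mathcal K\cap P(F)$ fixes $y$, and
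\begin{equation}\label{factor}
\mathcal K_\sigma=\prod_{\alpha(y-x_0)<0}(\mathcal K_\sigma\cap N_\alpha(F))\cdot(\mathcal K\cap P(F)),
\end{equation}
where the $N_\alpha$ are the root groups of the indivisible roots.

The group $\mathcal K_\sigma$ is transitive on the apartments containing $x_0$ and $y$. We may therefore choose $\delta'$ to preserve our apartment, and then it normalizes $P$ and $L$. Only finitely many sets $\delta'(\mathcal K\cap L(F))$ arise in this way. On none of them does $D$ vanish identically. Indeed, each is Zariski dense in $\delta'L$, which normalizes the parabolic subgroup $PN$ of $G$ and its Levi factor $L$, and so contains a geometric conjugate of $\mathbf T\theta$. Thus the supremum of $|D|$ on $\delta'\mathcal K_\sigma$ is bounded below, independently of $\sigma$.

The groups $\mathcal K_\sigma\cap N_\alpha(F)$ fall into finitely many classes under conjugation by the split torus of the apartment. Conjugating each factor of \eqref{factor} separately, we identify $\delta'\mathcal K_\sigma$ with one of finitely many compact open subsets of $\prod N_\alpha(F)\times P(F)$. The two-sided translates of $D$ span a finite-dimensional space, so under these identifications $D$ stays in a fixed finite-dimensional space of regular functions. Lemma \ref{sublevel} gives the required bound.
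\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
By a partition of unity, we may assume that $\phi$ is supported in a set $J\delta J$ as in \eqref{doublecoset}. By Lemmas \ref{cass} and \ref{compact}(1), the twisted characters belonging to the idempotent $e$ span a finite-dimensional space of distributions on this set. By (R2), the restriction of $\Theta$ lies in this span. So we may assume $\Theta=\Theta_V$. Lift $\phi$ to $J\times\delta J_M$, and let $\phi_M$ be its image on $\delta J_M$. Since $D$ is invariant, Lemma \ref{cass} gives
\[
\Theta_V(\phi-\phi^{[n]})=\Theta_{V_N}(\phi_M1_{A_n}).
\]
This tends to zero by Lemma \ref{compact}(2).
\end{proof}

\subsection{Euler--Poincar\'e functions}
Take $\theta=1$, and let $(\pi,V)$ be an irreducible representation of $G(F)$. Following \cite{Kot88,SS}, put
\[
f_\pi(g)=\sum_\sigma(-1)^{\dim\sigma}\vol(P_\sigma)^{-1}\,1_{P_\sigma}(g)\,\tr(g^{-1}\mid V^{U_\sigma}).
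\]
Here $\sigma$ runs over the facets of a closed chamber, $P_\sigma$ is its parahoric subgroup, and $U_\sigma=U_\sigma^{(r)}$ with $r$ large. The support of $f_\pi$ lies in a compact set independent of $\pi$.

\begin{lemma}\label{EP}
\begin{enumerate}
\item One has $\tr\pi'(f_\pi)=\sum_i(-1)^i\dim\mathrm{Ext}^i(\pi,\pi')$. If $\pi$ is a discrete series representation, then $f_\pi(1)$ is its formal degree $d(\pi)$.
\item The orbital integral of $f_\pi$ at a regular non-elliptic element is zero. For regular elliptic $\gamma$,
\[
\int_{G(F)}f_\pi(g^{-1}\gamma^{-1}g)\,dg=\Theta_\pi(\gamma)=\sum_{\gamma\sigma=\sigma}(-1)^{\dim\sigma}\tr(\gamma\mid V^{U_\sigma}).
\]
The set of facets fixed by $\gamma$ is finite and locally constant in $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace formula in (1) follows from the projective resolution of \cite{SS}. The value of $f_\pi(1)$ then follows from \cite{Mey} and the Plancherel formula.

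On a properly induced family the trace of $f_\pi$ is constant, since $f_\pi$ is supported on compact elements. It is zero for a generic member, by (1). So by (R2) the constant terms of $f_\pi$ have vanishing orbital integrals, which gives the first assertion of (2). The group $G(F)$ acts properly on the regular elliptic set, which gives the last assertion. Unfolding the integral and applying \eqref{lef} gives the two equalities.
\end{proof}

\section{Construction of the transfer}\label{s:global}

\subsection{The geometric side}\label{ss:geom}
A torsor over $F$ under a smooth affine group descends to the henselization of $\mathbb F_q(\varpi)$ \cite[\S3.5]{GGMB}, and so to a finite extension of $\mathbb F_q(\varpi)$ inside $F$. We may thus assume that the twisted group is defined over a global function field $K$ with a place $v$ such that $K_v=F$. It is unramified at almost all places, and split at infinitely many.

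Let $\Phi=\otimes\phi_w$ be a test measure on $\Gt(\bA)$, regarded as a function by means of the Tamagawa measure. It acts on $L^2([G])$ with kernel $\sum_{\delta\in\Gt(K)}\Phi(x^{-1}\delta y)$. For $c\in\fc^\rs(K)$ with $I_c$ anisotropic over $K$, put
\[
\mathcal J_c(\Phi)=\int_{[G]}\sum_{\delta\in X_c(K)}\Phi(x^{-1}\delta x)\,dx.
\]
Let $L(s,c)$ be the Artin $L$-function of $X^*(I_c)$. By Lemma \ref{fibers}, it is the same for $\Gt$ and for $H$. The following is the simplest case of stabilization, as in \cite{Kot86,Lab}.

\begin{lemma}\label{stab}
Suppose that, at some place $u$, the orbital integrals of $\phi_u$ along the orbits in $X_c(K_u)$ are all equal, and are zero unless $c$ is elliptic at $u$. Then
\[
\mathcal J_c(\Phi)=C\,L(1,c)\prod_wL_w(1,c)^{-1}S(c,\phi_w).
\]
Almost all factors are $1$, and $C>0$ depends only on $K$ and $\dim\fc$.
\end{lemma}

\begin{proof}
Write $I=I_c$ and $X=X^*(I)$. By Lang's theorem, $S(c,\phi_w)=L_w(1,c)$ for almost all $w$. We may assume that $X_c(\bA)\neq\emptyset$ and that $c$ is elliptic at $u$, since otherwise both sides vanish. Then $H^1(K,X)\to H^1(K_u,X)$ is injective, because each group is the group of Galois invariants in $X\otimes\mathbb Q/\mathbb Z$.

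Poitou--Tate duality now shows that a locally trivial class in $H^2(K,I)$ is trivial. So the gerbe $[X_c/G]$ is neutral and $X_c(K)\ne\emptyset$. The rational orbits are then indexed by $H^1(K,I)$, and the adelic orbits by $\bigoplus_wH^1(K_w,I)$. The image of the former in the latter is the kernel of the map to the dual group of $H^1(K,X)$, and $H^1(K_u,I)$ already surjects onto this dual group. By the hypothesis on $\phi_u$, the sum of the orbital integrals over rational orbits is therefore
\[
|\ker^1(K,I)|\,/\,|H^1(K,X)|
\]
times the sum over all adelic orbits. This ratio is the inverse of the Tamagawa number of $I$ \cite{Oes}, so it cancels the volume of $[I]$. The convergence factors of the Tamagawa measure on $I(\bA)$ give the stated formula.
\end{proof}

If $\phi_u$ is supported on regular elliptic elements, then the integral of the kernel along the diagonal is the finite sum $\mathcal J(\Phi)=\sum_c\mathcal J_c(\Phi)$. In particular, $\mathcal J(\Phi)$ depends only on the operator defined by $\Phi$. We use the same notation for $H$.

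\subsection{The spectral side}
Let $S$ be a finite set of places, containing $v$, outside which the twisted group is unramified. Let $\cH^S$ be the spherical Hecke algebra of $G$ outside $S$. It acts on forms on $H$ through $b$. Fix compact open subgroups $J\subset G(\bA)$ and $J_H\subset H(\bA)$ that are hyperspecial outside $S$. We will use elements of $\cH^S$ as multipliers, in the spirit of \cite{BLZZ}. This makes a spectral expansion for $\Gt$ unnecessary.

Up to unramified twist, there are finitely many cuspidal data $(M,\pi)$ whose induction to $G(\bA)$ has $J$-fixed vectors \cite{Har74}. The associated pseudo-Eisenstein series span a dense subspace of $L^2([G])^J$ \cite[\S II.1]{MW95}. Let $\fX$ be the disjoint union of the complex tori of unramified twists of these data, together with those for $(H,J_H)$.

An element of $\cH^S$, or a pair of elements of the Bernstein centers of $G(F)$ and $H(F)$, defines a regular function on $\fX$. This function determines its action on $L^2([G])^J$ and $L^2([H])^{J_H}$. By (P1) and (P3), we may attach to each $x\in\fX$ a semisimple parameter $\sigma_x\colon W_K\to\LG$ that is compatible with the local parameters at all places. For points coming from $H$ we compose with $\xi$.

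Call two points of $\fX$ \mathdef{equivalent} if they define the same character of $\cH^S$. If $x$ and $x'$ are equivalent, then $\rho\circ\sigma_x\cong\rho\circ\sigma_{x'}$ for every representation $\rho$ of $\LG$. To see this, note that each irreducible constituent is a twist of a Galois representation. Group the constituents by the $\ell$-adic valuation of the twist, and apply Chebotarev's theorem.

\begin{lemma}\label{sep}
Let $Y\subset\fX$ be a union of connected components that is closed under equivalence. Then some element of $\cH^S$ defines the function $1_Y$.
\end{lemma}

\begin{proof}
By \eqref{finitemap}, the ring $\mathcal O(\fX)$ is finite over the image of $\cH^S$. Suppose a maximal ideal of $\cH^S$ contained the kernels of both maps $\cH^S\to\mathcal O(Y)$ and $\cH^S\to\mathcal O(\fX\setminus Y)$. By lying over, it would give equivalent points in $Y$ and in its complement. So the two kernels are comaximal.
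\end{proof}

\subsection{Isolating one class}

\begin{construction}\label{data}
Fix a nonempty open set $\mathcal V\subset\fc^\rs(F)$ and a compact set $\mathcal C\subset\fc(F)$. Enlarge $S$ to contain two split places $u,u_1\ne v$. We choose a point $c_0\in\fc(K)\cap\mathcal V$ and matching pairs $(\phi_w,f_w)$ for all $w\neq v$, with nonzero stable orbital integrals at $c_0$.
\begin{enumerate}
\item For $w\notin S$, take the unit elements. Then $S(c,f_w)>0$ for every regular $c\in\fc(O_w)$. Indeed, the smooth locus of $\chi$ meets each geometric fiber of $H\to\fc$ in exactly one orbit \cite{Ste65}, so $c$ lifts to $H(O_w)$ by Lang's theorem and Hensel's lemma.

\item For $w\in S\setminus\{v,u,u_1\}$, take any matching pair with nonzero pushforward. Such pairs exist by Lemma \ref{regtransfer}.

\item At $u$, take a small ball $B$ of elliptic points. Over $B$ the torus $I_c$ is constant, and there are finitely many analytic sections of $\chi$ which meet each orbit exactly once. Choose $\phi_u$ and $f_u$ supported above $B$, with pushforward of density $1_B$, and with equal orbital integrals along the orbits of each fiber.

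\item At $u_1$, let $T$ be the split maximal torus of $H$. Take $a\in T(K_{u_1})$ with $|\alpha(a)|>1$ for all positive roots $\alpha$, and a character $\vartheta$ of $T(O_{u_1})$. By Hensel's lemma, $\chi$ maps $aT(O_{u_1})$ isomorphically onto the product of spheres $\{|c_i|=|\omega_i(a)|\}$, where the $\omega_i$ are the fundamental weights. These points are norms, since $\mathbf T\to\mathbf T_\theta$ is surjective on rational points. Let $f_{u_1}$ be the average, under conjugation by an Iwahori subgroup, of the measure $\vartheta^{-1}\,dt$ on $aT(O_{u_1})$. Let $\phi_{u_1}$ be a match.
\end{enumerate}
For large $a$, the product of spheres contains arbitrarily large balls. Strong approximation for the vector space $\fc$ then provides $c_0$. Finally, shrink $B$ around $c_0$ until no other point of $\fc(K)$ lies both in $\mathcal C$ and in the images of the supports at all $w\ne v$.
\end{construction}

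For $\phi\in\cH(\Gt)$ and $h\in\cH^S$, write $\mathcal J(h,\phi)=\mathcal J(h*(\phi\otimes\bigotimes_{w\ne v}\phi_w))$, and similarly for $H$. Lemma \ref{stab} and Proposition \ref{FL} give
\begin{equation}\label{compare}
\mathcal J(h,\phi)=\mathcal J(h,f)\qquad\text{if $\phi$ matches $f$.}
\end{equation}
They also give a constant $C'\neq0$ such that, for all $\phi$ and $f$ supported above $\mathcal C$,
\begin{equation}\label{isolate}
\mathcal J(1,\phi)=C'S(c_0,\phi),\qquad\mathcal J(1,f)=C'S(c_0,f).
\end{equation}

\begin{proposition}\label{idem}
If $\phi$ matches $f$, then $e_\fr*\phi$ matches $e_\fr*f$.
\end{proposition}

\begin{proof}
Apply Construction \ref{data}, with $\mathcal C$ containing the images of the supports of $e_\fr*\phi$ and $e_\fr*f$. Choose $J$ and $J_H$ fixing all the global test measures on the left. Let $Y\subset\fX$ be the set where $e_\fr=1$. For a faithful representation $\rho$, a point $x$ lies in $Y$ exactly when $\rho\circ\sigma_x$ is unipotent on $\fr$. So $Y$ is closed under equivalence, and Lemma \ref{sep} gives $h\in\cH^S$ that acts as $e_\fr$ on both $L^2([G])^J$ and $L^2([H])^{J_H}$. By \eqref{compare},
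\[
\mathcal J(1,e_\fr*\phi)=\mathcal J(h,\phi)=\mathcal J(h,f)=\mathcal J(1,e_\fr*f).
\]
By \eqref{isolate}, the two stable orbital integrals agree at a point of $\mathcal V$. They are locally constant and $\mathcal V$ is arbitrary, so they agree everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}
Let $\mathcal M\subset\cH(\Gt)$ be the subspace of measures that have a match. Let $\Theta$ be a linear form vanishing on $\mathcal M$. It is invariant, since $\mathcal M$ contains the kernel of $\chi_*$. Given $\phi$, choose $\fr$ with $e_\fr*\phi=\phi$, and put $\Theta'=\Theta(e_\fr*-)$. This distribution is bounded by Theorem \ref{finite}, and it vanishes on $\mathcal M$ by Proposition \ref{idem}. Each $\phi^{[n]}$ lies in $\mathcal M$ by Lemma \ref{regtransfer}. So Proposition \ref{limit} gives
\[
\Theta(\phi)=\Theta'(\phi)=\lim_n\Theta'(\phi^{[n]})=0.
\]
Hence $\mathcal M=\cH(\Gt)$.

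The vanishing condition on $f$ is clearly necessary. If $f$ satisfies it, then so does each $f^{[n]}$, and $f^{[n]}$ has a match by Lemma \ref{regtransfer}. The same argument, applied on $H$, shows that $f$ is killed by every linear form that kills the measures having a match. So $f$ has a match.\qed

\section{Functoriality}\label{s:func}

\subsection{Global parameters with dense image}
Hecke eigenvalues need not determine a global parameter up to conjugacy. We avoid this problem by imposing local conditions that force the image to be large.

\begin{lemma}\label{rigid}
Let $\sigma\colon\mathrm{Gal}(K^s/K)\to\LH$ have Zariski dense image. If $x\in\fX$ has the same Hecke eigenvalues as $\xi\circ\sigma$, then $\sigma_x$ is $\widehat G$-conjugate to $\xi\circ\sigma$, and $x$ is an isolated point of $\fX$.
\end{lemma}

\begin{proof}
The Frobenius eigenvalues of $\sigma_x$ are $\ell$-adic units, so $\sigma_x$ extends to the Galois group. Let $\Gamma\subset\LH\times\LG$ be the Zariski closure of the image of $(\sigma,\sigma_x)$; it is reductive. By Chebotarev's theorem, $\xi(g)$ and $g'$ have the same $\widehat G$-invariants for all $(g,g')\in\Gamma$. So the kernel of $\Gamma\to\LH$ is unipotent, and hence trivial. Thus $\sigma_x=\xi'\circ\sigma$ for an $L$-homomorphism $\xi'$ that is conjugate to $\xi$ on each semisimple element.

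Considering a generic element of $\widehat T_H$, we may assume $\xi'=\xi$ on $\widehat T_H$. Let $(E,h,E^-)$ be a principal $\mathfrak{sl}_2$-triple of $\widehat H$ with $h\in\mathrm{Lie}\,\widehat T_H$. Its image under $\xi$ is principal in $\widehat G$. Its image under $\xi'$ has the same neutral element, so after conjugating by $\widehat T$ the two images coincide. Now $E$, $E^-$ and $\mathrm{Lie}\,\widehat T_H$ generate $\mathrm{Lie}\,\widehat H$, so $\xi'=\xi$ on $\widehat H$. A principal triple has trivial centralizer in the adjoint group $\widehat G$, and therefore $\xi'=\xi$ on all of $\LH$.

In particular $\sigma_x$ has trivial centralizer, so $x$ cannot come from a proper Levi subgroup.
\end{proof}

\begin{lemma}\label{dense}
Let $u_1,u_2,u_3$ be distinct split places, where $u_1$ has a sufficiently large residue field. There is a character $\vartheta$ of $T(O_{u_1})$ with the following property. Let $\pi$ be a cuspidal automorphic representation of $H$ such that
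\begin{enumerate}
\item $\vartheta$ occurs in a Jacquet module of $\pi_{u_1}$ for a Borel subgroup containing $T$;
\item $\pi_{u_2}$ is supercuspidal;
\item $\pi_{u_3}$ has the same cuspidal support as the trivial representation.
\end{enumerate}
Then every parameter $\sigma$ of $\pi$ has Zariski dense image in $\LH$.
\end{lemma}

\begin{proof}
We first show that the monodromy operator $N$ of $\sigma$ at $u_3$ is regular. By \cite{Laf02}, every irreducible constituent of a representation composed with $\sigma$ is pure of some real weight. Half the weight defines a real cocharacter $\nu$ of $\widehat H$ that centralizes $\sigma$. At the unramified split places, $\nu$ is the real part of the Satake parameter.

By (3), we may assume that the real part of Frobenius at $u_3$ is $\rho_H$, the half sum of the positive roots of $H$. Then $N$ is a sum of simple root vectors (for the standard Borel subgroup or its opposite), indexed by a subset $\Delta'$ of the simple roots. The cocharacter $\nu$ commutes with Frobenius and with $N$, so it is central in the Levi subgroup given by $\Delta'$. Purity of the monodromy filtration \cite[1.8.4]{Del80} forces
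\[
\nu=\rho_H-\rho_{\Delta'},
\]
where $\rho_{\Delta'}$ is the half sum of the positive roots spanned by $\Delta'$. This $\nu$ is dominant.

Let $w$ be an unramified split place. By (2) and strong approximation, no simple factor of $H(K_w)$ acts trivially on the unitary representation $\pi_w$. Its matrix coefficients therefore vanish at infinity, by the Howe--Moore theorem. It follows that every simple root has a strictly positive coefficient in $\rho_H-\nu$ \cite[\S XI.3]{BW}. So $\Delta'$ contains all simple roots, and $N$ is regular.

Let $R$ be the identity component of the Zariski closure of the image of $\sigma$. It is reductive and contains a principal $\mathfrak{sl}_2$. So it is semisimple with trivial centralizer, and it has finite index in its normalizer. If $R$ has maximal rank, then it contains the root groups of all simple roots and their negatives, and $R=\widehat H$.

There are finitely many conjugacy classes of semisimple subgroups of $\widehat H$. Hence there are an integer $m\ge1$ and finitely many proper subtori of $\widehat T_H$, depending only on $\widehat H$, with the following property: if $R\neq\widehat H$ and $t\in\widehat T_H$ is conjugate into the normalizer of $R$, then $t^m$ lies in one of these subtori. When $q_{u_1}$ is large, there is an element $t$ of order dividing $q_{u_1}-1$ such that $t^m$ lies in none of them. Let $\vartheta$ be the corresponding depth-zero character. By (1), (P1) and (P3), the image of $\sigma$ contains a conjugate of $t$. Therefore $R=\widehat H$.
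\end{proof}

\subsection{Excursion operators}

\begin{proposition}\label{Ztransfer}
If $\phi$ matches $f$ and $\zeta\in\mathcal E$, then $\zeta*\phi$ matches $\zeta*f$.
\end{proposition}

\begin{proof}
By Theorem \ref{main}(1), the measure $\zeta*\phi$ matches some $f'$. Apply Construction \ref{data} with $u_1$ and $\vartheta$ as in Lemma \ref{dense}, with $u_2,u_3\in S$, and with $\mathcal C$ large. At $u_2$, take a supercuspidal matrix coefficient that is nonzero at $1$. At $u_3$, take the Euler--Poincar\'e function of the trivial representation. Both have nonzero pushforward: the first by Proposition \ref{identity}, the second because its total mass is $1$. Their regular orbital integrals are supported on elliptic points, so both have matches by Theorem \ref{main}(1). Choose $J$ and $J_H$ fixing all the measures involved.

Because of the choice at $u_2$, on $H$ the quantity $\mathcal J(h,-)$ is a trace on cusp forms. By Lemmas \ref{cass} and \ref{EP}, only representations satisfying the hypotheses of Lemma \ref{dense} contribute to it. Let $Y\subset\fX$ be the set of points equivalent to such a representation of level $J_H$. By Lemmas \ref{rigid} and \ref{dense}, $Y$ consists of finitely many isolated points, and equivalent points of $Y$ have conjugate parameters. So by Lemma \ref{sep} there are $\varepsilon,h\in\cH^S$ which vanish outside $Y$ and equal $1$ and $\zeta$, respectively, on $Y$. Using \eqref{compare} twice, we get
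\[
\mathcal J(1,f')=\mathcal J(\varepsilon,f')=\mathcal J(\varepsilon,\zeta*\phi)=\mathcal J(h,\phi)=\mathcal J(h,f)=\mathcal J(1,\zeta*f).
\]
As before, \eqref{isolate} gives $\chi_*f'=\chi_*(\zeta*f)$.
\end{proof}

\subsection{Finite distributions}
An eigendistribution of $\mathcal E$ need not be a virtual character, since it may involve derivatives of induced characters. We show how to remove these derivatives.

Let $\delta\in\Gt^\rs(F)$ lie above $c$, and let $n$ be the order of $\theta$. Then $\delta^n\in I_c(F)$. Its valuation, divided by $n$, is a rational cocharacter $\nu$ of $I_c$ defined over $F$. Choose $m\ge1$ such that $m\nu$ is integral, and put $a=(m\nu)(\varpi)$. For $k\ge0$, the element $\delta a^k$ is regular, with the same stabilizer and the same parabolic subgroups as $\delta$. The element $a$ centralizes $M$ and $\delta$. So Lemma \ref{cass} shows that, for any virtual character $\Theta$, the sequence $\Theta(\delta a^k)$ is a linear combination of exponentials $z^k$.

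If $\gamma\in H(F)$ lies above the same point $c$, then $(\delta^n)_H=\gamma^n$. So the element attached to $\gamma$ is $a_H$, and
\begin{equation}\label{rays}
\chi(\delta a^k)=\chi(\gamma a_H^k).
\end{equation}

\begin{lemma}\label{noderiv}
Let $\Theta$ be a bounded invariant distribution killed by an ideal $\mathfrak a\subset\mathcal E$ of finite codimension. Then $\Theta$ is a function on the regular set, and
\[
\Theta(\delta a^k)=\sum_jP_j(k)z_j^k\qquad(k\ge0)
\]
for polynomials $P_j$ and distinct $z_j\in\bC^\times$. There is a virtual twisted character $\Theta^0$, whose constituents have parameters killed by $\mathfrak a$, such that
\[
\Theta^0(\delta)=\sum_jP_j(-1/m)\qquad\text{for all regular $\delta$.}
\]
\end{lemma}

\begin{proof}
Let $e$ be an idempotent bounding $\Theta$. By (R2) and (R3), the coinvariants $\mathcal I$ of $e*\cH(\Gt)$ embed in the coordinate ring $\mathcal B$ of finitely many induced families. By \eqref{finitemap}, $\mathcal B$ is finite over the image of $\mathcal E$, and this image is Noetherian by the Artin--Tate lemma. By the Artin--Rees lemma, $\mathcal I\cap\mathfrak a^s\mathcal B\subset\mathfrak a\mathcal I$ for some $s$. Hence $\Theta$ extends to a linear form on $\mathcal B/\mathfrak a^s\mathcal B$. This means that $\Theta$ is a finite sum
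\[
\Theta=\sum_iQ_i(\partial_\lambda)\,\Theta_{\Ind(\tau_i\otimes e^{\langle\lambda,\mathrm H_i\rangle})}\big|_{\lambda=0}.
\]
Here $\tau_i$ is a representation of a twisted Levi subgroup $L_i^+(F)$, the homomorphism $\mathrm H_i$ records the valuations of the rational characters of $L_i^+$, and $Q_i$ is a polynomial. The parameter of $\Ind\tau_i$ is killed by $\mathfrak a$. Put
\[
\Theta^0=\sum_iQ_i(0)\,\Theta_{\Ind\tau_i}.
\]

By (R1), the value of $\Theta_{\Ind\tau_i}$ at $\delta a^k$ is a finite sum over conjugates $\delta'a'^k$ lying in $L_i^+(F)$. The index set does not depend on $k$, because the stabilizer of a regular element of $L_i^+$ lies in $L_i$. Each term is $\Theta_{\tau_i}(\delta'a'^k)$ times a discriminant factor, and is a combination of exponentials in $k$. Applying $Q_i(\partial_\lambda)$ multiplies this term by
\[
Q_i(\mathrm H_i(\delta'a'^k))=Q_i((1+km)\mathrm H_i(\delta')).
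\]
This is a polynomial in $k$ whose value at $k=-1/m$ is $Q_i(0)$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2) and (3)}
We first make two remarks about $H$. Proposition \ref{Ztransfer}, applied to the twisted group $H$ itself, shows that
\[
\mathcal S_\fr=\chi_*(e_\fr*\cH(H))
\]
is a module over the algebra $\mathcal E_H$ attached to $H$. By Theorem \ref{finite} and the proof of Lemma \ref{noderiv}, it is a finite module over a Noetherian quotient of $\mathcal E_H$, and likewise for $\mathcal E$.

Next, if a distribution $\Theta$ on $H(F)$ as in Lemma \ref{noderiv} is stable, then so is $\Theta^0$. Indeed, by \eqref{rays} the value $\Theta^0(\gamma)$ depends only on $\chi(\gamma)$, and Proposition \ref{limit} applies.

\emph{Lifting.} Let $\Theta$ be a stable virtual character of $H(F)$. By part (1), the rule $\widetilde\Theta(\phi)=\Theta(f)$ defines a stable distribution on $\Gt(F)$. On regular elements it is given by $\widetilde\Theta(\delta)=\Theta(\gamma)$. It is bounded, by Proposition \ref{idem} and Theorem \ref{finite}. By Proposition \ref{Ztransfer}, it is killed by the ideal $\mathfrak a$ of functions vanishing at $\xi\circ\psi_\pi$ for all constituents $\pi$ of $\Theta$.

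By \eqref{rays}, the sequence $\widetilde\Theta(\delta a^k)=\Theta(\gamma a_H^k)$ is a combination of exponentials, so the polynomials in Lemma \ref{noderiv} are constant. Thus $\widetilde\Theta$ agrees with $\widetilde\Theta^0$ on the regular set, and hence everywhere by Proposition \ref{limit}. So $\widetilde\Theta$ is a virtual twisted character with the stated parameters.

\emph{Surjectivity.} Let $\Xi$ be a stable virtual twisted character, and choose $\fr$ such that $e_\fr$ fixes it. Then $\Xi$ is a linear form on the $\mathcal E$-submodule $\chi_*(e_\fr*\cH(\Gt))$ of $\mathcal S_\fr$, killed by an ideal $\mathfrak a$ of finite codimension. By the Artin--Rees lemma it extends to a linear form on the finite-dimensional $\mathcal E_H$-module $\mathcal S_\fr/\mathfrak a^s\mathcal S_\fr$, for some $s$. This gives a stable distribution $\Theta$ on $H(F)$, to which Lemma \ref{noderiv} applies, with $\Theta(\gamma)=\Xi(\delta)$ above every norm. By \eqref{rays}, the stable virtual character $\Theta^0$ satisfies the same identity. So its lift is $\Xi$, by Proposition \ref{limit}.

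\emph{Discrete series.} Let $\pi$ be a discrete series representation of $H(F)$, and let $\mathfrak m\subset\mathcal E_H$ be the maximal ideal of $\psi_\pi$. Put $\mu=\chi_*f_\pi$, which lies in $\mathcal S_\fr$ for small $\fr$. Since $f_\pi(1)=d(\pi)\neq0$, Proposition \ref{identity} shows that $\mu\neq0$. Lemma \ref{EP}(1) and (R2) show that $\mathfrak m\mu=0$. By Krull's intersection theorem, $\mu$ has nonzero image in $\mathcal S_\fr/\mathfrak m^s\mathcal S_\fr$ for some $s$.

Choose a linear form $\Theta$ on this quotient with $\Theta(f_\pi)\neq0$. Then $\Theta^0$ is a stable virtual character with parameter $\psi_\pi$. For compact regular $\gamma$ we have $a=1$, so $\Theta^0(\gamma)=\Theta(\gamma)$. Proposition \ref{limit} therefore gives $\Theta^0(f_\pi)=\Theta(f_\pi)\neq0$. By Lemma \ref{EP}(2) and part (1), $f_\pi$ has a match $\phi$. The lift of $\Theta^0$ is nonzero on $\phi$.\qed

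\appendix
\section{Two consequences of the simple trace formula}\label{app}

In this appendix $\theta=1$, and $G$ is any simply connected semisimple group over $F$. We prove the two results used above.

\begin{theorem}\label{finite}
For each $\fr$, only finitely many Bernstein components of $G(F)$ have parameters trivial on $\fr$.
\end{theorem}

\begin{proposition}\label{identity}
If $f\in\cH(G)$ satisfies $\chi_*f=0$, then $f(1)=0$.
\end{proposition}

Globalize $G$ as in \S\ref{ss:geom}, and fix distinct split places $u,w,w'\neq v$. Fix a supercuspidal representation $\pi_u$ of $G(K_u)$ and an idempotent matrix coefficient $f_u$ that projects onto a line in $\pi_u$. Every global test function below has component $f_u$ at $u$. It then acts through the cusp forms, with trace
\[
\mathcal T(f)=\int_{[G]}\sum_{\gamma\in G(K)}f(x^{-1}\gamma x)\,dx.
\]

\subsection{Keeping only regular elliptic terms}
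We use regular test functions in the manner of Flicker \cite{Fli}. Let $\mathcal I$ be an Iwahori subgroup at $w'$. Let $\lambda$ be a regular dominant cocharacter such that $\langle\mu,\lambda\rangle\ne0$ whenever $\mu$ is Weyl-conjugate to the sum of the roots in the unipotent radical of a proper parabolic subgroup. Put $\mathcal U=e_{\mathcal I}*\lambda(\varpi_{w'})*e_{\mathcal I}$. It is invertible in the Iwahori--Hecke algebra.

\begin{lemma}\label{regular}
Let $f$ be supported in a fixed compact subset of $G(\bA^{w'})$. For all $k$ larger than a bound depending only on this set, only regular elliptic elements of $G(K)$ contribute to $\mathcal T(f\otimes\mathcal U^k)$.
\end{lemma}

\begin{proof}
By the argument for \eqref{doublecoset}, the support of $\mathcal U^k$ consists of conjugates of elements of $\lambda(\varpi_{w'})^kT(O_{w'})$, where $T$ is the split maximal torus. These elements are regular.

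Suppose that a contributing element $\gamma$ lies in a proper $K$-parabolic subgroup, and let $d\in K^\times$ be its determinant on the nilradical. The product of the absolute values of $d$ away from $w'$ is bounded above and below. Its valuation at $w'$ is $k\langle\mu,\lambda\rangle$ for some $\mu$ as above. For large $k$ this contradicts the product formula.
\end{proof}

\subsection{Keeping only the identity}
In characteristic $p$, unipotent terms cannot be removed by shrinking the level. We cancel them with an alternating sum.

\begin{lemma}\label{onlyone}
For each compact set $\mathcal C\subset G(\bA^w)$ there are a test function $\eta$ on $G(K_w)$ and a constant $C\neq0$ such that $\mathcal T(f\otimes\eta)=Cf(1)$ for all $f$ supported in $\mathcal C$.
\end{lemma}

\begin{proof}
For integers $r\ge1$, let $G_{\sigma,r}$ be the Moy--Prasad subgroups of the split group $G(K_w)$, and put
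\[
\eta_r=\sum_\sigma(-1)^{\dim\sigma}\vol(P_\sigma)^{-1}1_{G_{\sigma,r}},
\]
the sum being over the facets of a closed chamber. The value $\eta_r(1)$ is independent of $r$. It is nonzero, being the formal degree of the Steinberg representation up to sign. We show that $\mathcal T(f\otimes\eta_r)$ is constant for $r\ge r_0(\mathcal C)$, and that it tends to $\vol([G])\eta_1(1)f(1)$. Then $\eta=\eta_{r_0}$ has the required property.

\emph{Step 1: only unipotent elements contribute.} Let $A$ be a maximal $K$-split torus, and $N_0$ the unipotent radical of a minimal $K$-parabolic subgroup containing it. By reduction theory \cite{Har69}, there is a compact set $\Omega$ with
\[
G(\bA)=\bigcup_\lambda G(K)a_\lambda\Omega,\qquad a_\lambda=\lambda(\varpi_w^{-1}),
\]
where $\lambda$ now runs over the dominant cocharacters of $A$. Embed $G$ in $\mathrm{GL}_n$ so that $A$ acts diagonally with weights $\mu_i$. Let $J_s\subset G(K_w)$ be the congruence subgroup of level $s$.

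Suppose that $\gamma$ contributes to the integrand for $f\otimes1_{G_{\sigma,r}}$ at a point of $a_\lambda\Omega$. Then $\gamma$ is bounded away from $w$, and $a_\lambda^{-1}\gamma a_\lambda\in J_{r-c}$. By the product formula, $(\gamma-1)_{ij}=0$ unless $\langle\mu_i-\mu_j,\lambda\rangle\ge r-c'$. The constants $c$ and $c'$ depend only on $\mathcal C$. So for $r\geq r_0(\mathcal C)$ we have $\gamma\in N_0(K)$, and $\gamma=1$ unless $\|\lambda\|\ge c_1r$, for some $c_1>0$.

\emph{Step 2: independence of $r$.} Let $\mathcal N\subset G(K_w)$ be the union of the unipotent radicals of the $K_w$-Borel subgroups. It is closed, and it lies in the open set $\bigcup_xG_{x,r_0}$. By Step 1, the restriction of $\mathcal T(f\otimes-)$ to this open set is an invariant distribution $\mathcal T'$ on $\mathcal N$.

The crossed product $\mathcal R=C_c^\infty(\mathcal N)\rtimes G(K_w)$ carries the trace $\varphi\mapsto\mathcal T'(\varphi(-,1))$. Its nondegenerate modules are the equivariant sheaves on $\mathcal N$. Consider the idempotents
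\[
\varepsilon_{\sigma,r}=1_{\mathcal N\cap G_{\sigma,r}}\,e_{P_\sigma}\in\mathcal R.
\]
The projective modules $\mathcal R\varepsilon_{\sigma,r}$ form a complex whose stalk at $\gamma$ is the chain complex of the nonempty convex subcomplex $\{x:\gamma\in G_{x,r}\}$ of the building. So for every $r$ this complex resolves the constant sheaf. By Schanuel's lemma, the class $\sum_\sigma(-1)^{\dim\sigma}[\varepsilon_{\sigma,r}]\in K_0(\mathcal R)$ is independent of $r$. Its trace is $\mathcal T'(\eta_r)$.

\emph{Step 3: the limit} (cf.\ \cite{Sav}). Let $k_r(x)$ be the integrand for $f\otimes1_{G_{\sigma,r}}$. We show that $\int k_r\to\vol([G])f(1)$. From now on the constants may depend on $f$. By Step 1, $k_r=f(1)$ on $a_\lambda\Omega$ when $\|\lambda\|<c_1r$.

On the other hand, $k_r=0$ on $a_\lambda\Omega$ when $\|\lambda\|>c_2r$, for a suitable $c_2$. To see this, let $N$ be the unipotent radical of the maximal parabolic subgroup attached to a simple root $\alpha$. By strong approximation, $N(\bA)=N(K)J'C_w$, with $J'\subset N(\bA^w)$ a small compact open subgroup and $C_w\subset N(K_w)$ compact. If $\langle\alpha,\lambda\rangle-r$ is large, then $a_\lambda^{-1}C_wa_\lambda$ lies in every $\Omega$-conjugate of $G_{\sigma,r}$. Any function of our level then equals its constant term on $a_\lambda\Omega$. Since the kernel is cuspidal, it vanishes there.

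It remains to treat the intermediate range. Choose a compact open subgroup $J_N\subset N_0(\bA^w)$ containing all contributing elements, and consider the finite groups
\[
\Gamma_{\lambda,s}=N_0(K)\cap(J_N\times a_\lambda J_sa_\lambda^{-1}).
\]
The set $a_\lambda(J_N\times J_0)\Omega$ is stable under $\Gamma_{\lambda,0}$. So the image of $a_\lambda\Omega$ in $[G]$ has volume $O(|\Gamma_{\lambda,0}|^{-1})$. On this image, $k_r=O(|\Gamma_{\lambda,r-c}|)$.

Some non-multipliable positive root $\beta$ satisfies $\langle\beta,\lambda\rangle\ge\epsilon\|\lambda\|$, with $\epsilon>0$ fixed. Apply the Riemann--Roch theorem to a line in its root group. This gives, up to constant factors,
\[
|\Gamma_{\lambda,0}|\gg q_w^{\epsilon\|\lambda\|},\qquad[\Gamma_{\lambda,0}:\Gamma_{\lambda,s}]\gg q_w^{\min(s,\epsilon\|\lambda\|)}.
\]
By the first bound, the region $\|\lambda\|\ge c_1r$ has volume tending to zero. By the second, each of the polynomially many $\lambda$ with $c_1r\le\|\lambda\|\le c_2r$ contributes an amount exponentially small in $r$ to $\int|k_r|$. This proves the limit.
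\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Form a test function $f'$ away from $w,w'$ with the following components: $f$ at $v$, $f_u$ at $u$, the Euler--Poincar\'e function of the trivial representation at one more split place, and characteristic functions of compact open subgroups elsewhere. By Lemma \ref{onlyone}, $\mathcal T(f'\otimes\eta\otimes e_{\mathcal I})$ is a nonzero multiple of $f(1)$.

The operator $\mathcal U$ has finitely many eigenvalues on the cusp forms of the relevant level, and they are nonzero. Choose a polynomial $Q$ that equals $1$ at all of them and vanishes to high order at $0$. Replacing $e_{\mathcal I}$ by $Q(\mathcal U)$ does not change the trace. By Lemmas \ref{regular}, \ref{EP} and \ref{stab}, the trace is then a linear combination of the numbers $S(c,f)$, and these are all zero.
\end{proof}

\subsection{Supercuspidal representations}
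The next two lemmas separate the size of a character from the size of the formal degree. Comparisons of this kind were proposed and studied in \cite{KST}.

\begin{lemma}\label{charbound}
For fixed regular elliptic $\gamma\in G(F)$, the values $\Theta_\pi(\gamma)$ are bounded as $\pi$ runs over the irreducible supercuspidal representations.
\end{lemma}

\begin{proof}
Let $T$ be the centralizer of $\gamma$. By Proposition \ref{limit}, $1=\Theta_\pi(f_\pi)=\lim_n\Theta_\pi(f_\pi^{[n]})$. So Lemma \ref{EP} and the Weyl integration formula bound $\int_{T(F)}|D|\,|\Theta_\pi|^2$ independently of $\pi$.

Choose an open subgroup $T'\subset T(F)$ such that $|D|$ and the set of fixed facets are constant on $\gamma T'$. By Lemma \ref{EP}(2), for $t\in T'$ we have a finite expansion
\[
\Theta_\pi(\gamma t)=\sum_\vartheta a_\vartheta\vartheta(t)
\]
in characters of $T'$, where the $a_\vartheta$ are algebraic integers. The $L^2$ bound gives $\sum|a_\vartheta|^2\le C$, with $C$ independent of $\pi$.

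The conjugates of $\pi$ under $\mathrm{Aut}(\bC)$ are also supercuspidal. So the same bound holds for each Galois conjugate of the family $(a_\vartheta)$. The mean square absolute value of the conjugates of a nonzero algebraic integer is at least $1$. Hence at most $C$ of the $a_\vartheta$ are nonzero, and $|\Theta_\pi(\gamma)|\le C$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{degree}
Only finitely many irreducible supercuspidal representations have formal degree below a given bound.
\end{lemma}

\begin{proof}
The adjoint representation of $G$ has no nonzero coinvariants, because the coroots span $\mathfrak t$. An open subgroup $J\subset G(F)$ is Zariski dense. So for suitable $g_i\in J$, the map $(x_i)\mapsto\prod_i[g_i,x_i]$ is submersive at the identity. Thus every compact open subgroup has finite abelianization.

It follows that the pro-$p$ Iwahori subgroup $\mathcal I^+\subset G(F)$ has finitely many open subgroups of each index. Its irreducible representations are monomial, so it has finitely many of each dimension. Each of them occurs in only finitely many supercuspidal representations. Given $k$, it follows that for all but finitely many $(\pi,V)$, every $\dim V^{U_\sigma}$ is divisible by $p^k$. But
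\[
0<\vol(\mathcal I^+)\,d(\pi)=\sum_\sigma(-1)^{\dim\sigma}\frac{\dim V^{U_\sigma}}{[P_\sigma:\mathcal I^+]},
\]
and the denominators are fixed. So $d(\pi)$ is at least a fixed multiple of $p^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\Pi_\fr$ be the set of irreducible supercuspidal representations whose parameter is trivial on $\fr$. We first show that it is finite.

Fix a compact open subgroup $J$ away from $v,u,w,w'$. The supports of the functions $f_\pi$ lie in one compact set, so a single $\eta$ in Lemma \ref{onlyone} serves for all $f_\pi\otimes f_u\otimes e_J\otimes e_{\mathcal I}$. Let $\eta$ be bi-invariant under $J_w$. For $\pi\in\Pi_\fr$, let $\mathcal A_\pi$ be the multiplicity space of $\pi$ in the image of $f_u\otimes e_J\otimes e_{J_w}\otimes e_{\mathcal I}$ on cusp forms. By Lemmas \ref{EP} and \ref{onlyone}, the trace of $\eta$ on $\mathcal A_\pi$ is a fixed nonzero multiple of $d(\pi)$. Since $\eta$ acts with norm at most $\|\eta\|_1$, we get
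\begin{equation}\label{lower}
d(\pi)\le C\dim\mathcal A_\pi.
\end{equation}

We claim that the eigenvalues of $\mathcal U$ on all the spaces $\mathcal A_\pi$ lie in one finite subset of $\bC^\times$. Let $\sigma$ be the parameter of a contributing automorphic representation, and $\rho$ a faithful representation of $\LG$. By (P3), the conductor of $\rho\circ\sigma$ is bounded: at $v$ by hypothesis, and elsewhere because the level is fixed. So its irreducible constituents lie in a finite set, up to twists by characters of the Galois group of the constant field \cite{Laf02,EK}. The eigenvalues of a Frobenius element at $u$ are determined by $\pi_u$, which leaves finitely many twists. Hence there are finitely many possible parameters at $w'$, and the claim follows.

Choose a polynomial $Q$ that equals $1$ on this finite set and vanishes to high order at $0$. Then
\[
\dim\mathcal A_\pi=\mathcal T(f_\pi\otimes f_u\otimes e_J\otimes e_{J_w}\otimes Q(\mathcal U)).
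\]
By Lemma \ref{regular}, the right side is a linear combination of finitely many regular orbital integrals of $f_\pi$, with points and coefficients independent of $\pi$. It is bounded, by Lemmas \ref{EP} and \ref{charbound}. By \eqref{lower} and Lemma \ref{degree}, the set $\Pi_\fr$ is finite.

Finally, let $M$ be a Levi subgroup of $G$, and let $\tau$ be an irreducible supercuspidal representation of $M(F)$ whose parameter is trivial on $\fr$. The group $M_{\mathrm{der}}$ is simply connected. The restriction of $\tau$ to $M_{\mathrm{der}}(F)$ is a finite direct sum of supercuspidal representations \cite{Sil,Hen}. By (P1) and the case just treated, the summands lie in a finite set.

Suppose that $\tau$ and $\tau'$ have a common summand. The abelian group $(M/M_{\mathrm{der}})(F)$ has an eigenvector in the finite-dimensional space $\mathrm{Hom}_{M_{\mathrm{der}}(F)}(\tau,\tau')$. So $\tau'$ is a twist of $\tau$ by a character of this torus, and by (P1) the parameter of the character is trivial on $\fr$. There are finitely many such characters up to unramified twist. Hence only finitely many inertial classes $(M,\tau)$ occur.
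\end{proof}

\end{document}
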